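\documentclass[oneside,a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\begin{document}
\title{Periodicity and decidability of tilings of $\Z^2\times K$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $K$ be a finite abelian group. If $K$ is cyclic of prime power order, we
show that the periodic tiling conjecture holds in $\Z^2\times K$ and that the
tiling problem is decidable. Both statements fail for $K=\Z/24$, for
$K=(\Z/2)^5$, and for most other $K$. This settles the conjecture for every $K$
whose order has at least five prime factors, apart from the groups
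$\Z/p^k\times\Z/2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finitely generated abelian group and let $F\subset G$ be finite. We
write $F\oplus A=G$, and call $A$ a {\it tiling\/} by $F$, when the sets $F+a$,
$a\in A$, partition $G$. A tiling is {\it periodic\/} if its stabilizer has
finite index. The {\it tiling problem\/} for $G$ asks whether a given $F$ has a
tiling. The following statement goes back to Stein \cite{St} and to Lagarias and
Wang \cite{LW}.

\medskip
{\bf Periodic tiling conjecture for $G$ : }{\it Every finite subset of $G$ that
has a tiling has a periodic one.\/}

\medskip
When $G$ has rank at most one, this follows from the pigeonhole principle (see
\cite{N}, \cite{GT2}). Bhattacharya \cite{Bh} proved it for $\Z^2$, and
Greenfeld and Tao \cite{GT1} gave a quantitative proof. They later found a
counterexample in $\Z^2\times K$ for a very large $2$-group $K$ \cite{GT2}, and
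showed that tiling periodic subsets of $\Z^2\times K$ is undecidable when the
finite group $K$ is part of the input \cite{GT3}. A recent preprint of OpenAI
\cite{O} gives a counterexample in $\Z^3$, and Demaine and Langerman \cite{DL}
show that the tiling problem for $\Z^3$ is undecidable. These two results pass
to all groups of rank at least three. Both are obtained through $\Z^2\times K$,
with a large cyclic group $K$ built for the purpose.

The groups that remain are those of rank two, and the question is how much
torsion Bhattacharya's theorem can tolerate. We show that the answer depends on
the structure of $K$ and not on its size. Prime factors are always counted with
multiplicity.

\begin{theorem}\label{main}
Let $K$ be a finite abelian group and let $G=\Z^2\times K$.
\begin{enumerate}
\item If $K$ is cyclic of prime power order, then the periodic tiling conjecture
holds for $G$, and the tiling problem for $G$ is decidable.
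\item If $K=K_0\times L$, where $|K_0|$ has at least three prime factors and
$|L|\ge3$, then the conjecture fails for $G$, and the tiling problem for $G$ is
undecidable.
\end{enumerate}
\end{theorem}

The two cases are close to complementary.

\begin{cor}\label{dich}
Suppose $|K|$ has at least five prime factors and $K$ is not of the form
$\Z/p^k\times\Z/2$. Then the following are equivalent : the conjecture holds for
$\Z^2\times K$; the tiling problem for $\Z^2\times K$ is decidable; $K$ is cyclic
of prime power order.
\end{cor}

The classification is not complete. We leave open the groups
$\Z/p^k\times\Z/2$, and those $K$ with at most four prime factors that fall
under neither case of Theorem \ref{main}. The case $K=\Z/8\times\Z/3$ yields a
form of the results of \cite{O} and \cite{DL} with a fixed bound on the
thickness of the tile.

\begin{cor}\label{thin}
It is undecidable whether a finite subset of $\Z^2\times\{0,\ldots,24\}$ tiles
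$\Z^3$. Some such set tiles $\Z^3$ and has no periodic tiling.
\end{cor}

Most of the work goes into the following reduction.

\begin{theorem}\label{red}
Let $K$ be as in Theorem \ref{main}(2). From a finite set $W$ of Wang tiles one
can compute finite sets $F_1,\ldots,F_m\subset\Z^2\times K$ of equal size that
have no common periodic tiling, and that have a common tiling if and only if $W$
tiles the plane.
\end{theorem}

A tile detects only part of each fibre of a tiling over $\Z^2$, and this part is
a sum of functions carried by lines. When $K=\Z/p^k$, we show that the data on
the lines through a point can be recombined freely. In the second case of
Theorem \ref{main}, a fibre can forbid one combination of three bits carried by
three lines. The earlier constructions enlarge $K$ until every rule can be
checked at every point. Since our $K$ is given, we check a single forbidden
combination at each point, chosen pseudorandomly. All auxiliary data are stored
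in residue classes of $\Z^2$.

Several ideas are borrowed. Section 2 combines the averaging and positivity
argument of \cite{GT1} with the ergodic argument of \cite{Bh}. The use of
$p$-adic digits to exclude periodicity comes from \cite{GT2}, and the use of two
valuations as the coordinates of a Wang tiling comes from \cite{AL} and
\cite{GT3}. The way we place variables in cyclic groups of coprime orders, and
force their labels to occur, is in the spirit of the cyclic encoding of \cite{O}
and \cite{DL}. Lemma \ref{stack} adapts the stacking construction of \cite{GT2}.

Section 2 treats $\Z/p^k$ and is independent of the rest. In section 3 we encode
Wang tiles by rules on three lines that tolerate a small density of errors. In
section 4 these rules become a colouring problem on a periodic pattern. In
section 5 we force this pattern to appear, which proves Theorem \ref{red}. The
other statements are deduced in section 6.

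\section{Periodic decomposition}

In this section $K=\Z/p^k$ and $F$ tiles $G=\Z^2\times K$. For $S\subset G$ and
$x\in\Z^2$ we put $S_x=\{g:(x,g)\in S\}$. We start with the standard dilation
lemma (\cite{T}, \cite{Bh}).

\begin{lemma}\label{dil}
If $F\oplus A=G$ and every prime factor of $r\ge1$ exceeds $|F|$, then
$\sum_{f\in F}1_A(\gamma-rf)=1$ for all $\gamma\in G$.
\end{lemma}

{\bf Proof.} If $r$ is prime, the sum is congruent modulo $r$ to
$1_F^{*r}*1_A=|F|^{r-1}$, hence to $1$. It lies between $0$ and $|F|<r$, so it
equals $1$. The general case follows by iteration. $\Box$

\medskip
Let $I$ be the set of $1\le j\le k$ such that all characters of order $p^j$ sum
to zero on every $F_y$. A function on $K$ is orthogonal to these characters
exactly when, in each class modulo $p^{j-1}$, it has equal sums on the $p$
classes modulo $p^j$.

For a class $Z$ modulo $p^j$ we define a family $\cU(Z)$ of subsets of $Z$; these
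are the homogeneous sets of \cite{FFS}. If $j=k$ then $\cU(Z)=\{Z\}$. Otherwise
let $Z_1,\ldots,Z_p$ be the classes modulo $p^{j+1}$ in $Z$. If $j+1\notin I$
then $\cU(Z)=\bigcup\cU(Z_i)$. If $j+1\in I$ then $\cU(Z)$ consists of the sets
$U_1\cup\cdots\cup U_p$ with $U_i\in\cU(Z_i)$.

Put $\cU=\cU(K)$, and let $\cV$ be the real span of $\cU$, sets being identified
with their indicator functions. Induction on the classes shows that $\cV$
consists of all functions orthogonal to the characters of order $p^j$, $j\in I$.
Characters of equal order are Galois conjugate, so $\cV$ is also the span of the
sets $g-F_y$.

\begin{lemma}\label{tree}
\begin{enumerate}
\item If $F\oplus A=G$, then $|U\cap A_x|\le1$ for all $U\in\cU$ and all $x$.
\item A linear functional on $\cV$ with non-negative integer values on $\cU$ has
the form $v\mapsto\sum_g v(g)a(g)$ for some $a:K\to\Z_{\ge0}$.
\end{enumerate}
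\end{lemma}

{\bf Proof.} Suppose $a\ne a'$ lie in $U\cap A_x$. Then $a-a'$ is a unit times
$p^{j-1}$ for some $j\in I$. A non-empty $F_y$ contains two elements $g,g'$ whose
difference has the same form. Hence $a+rg=a'+rg'$ for some prime $r>|F|$. The
point $(x+ry,a+rg)$ is then counted twice in Lemma \ref{dil}.

We prove (2) for each $\cU(Z)$ by induction. Only the case $j+1\in I$ needs an
argument. Extend the functional to the sum of the spans of the $\cU(Z_i)$. Let
$\lambda_i$ be its components, and let $m_i$ be the minimum of $\lambda_i$ on
$\cU(Z_i)$. The members of $\cU(Z_i)$ have equal size, so a constant function on
$\cU(Z_i)$ is linear. Now apply the induction hypothesis to
$\lambda_1+m_2+\cdots+m_p$ and to $\lambda_i-m_i$ for $i\ge2$. $\Box$

\medskip
Let $\Delta$ be a finite set of at least two pairwise independent vectors in
$\Z^2$, and let $\Lambda_\Delta$ be the intersection of the groups $\Z h+\Z h'$,
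$h\ne h'\in\Delta$.

\begin{lemma}\label{poly}
For $h\in\Delta$ let $\phi_h:\Z^2\to\R$ be bounded and $h$-invariant. If
$\sum\phi_h$ is constant, then each $\phi_h$ is periodic. If $\sum\phi_h$ is
integer valued, then on each coset of $\Lambda_\Delta$ the function $\phi_h$
modulo $1$ is periodic or has dense image.
\end{lemma}

{\bf Proof.} Let $e$ generate $\Lambda_\Delta$ modulo $\Lambda_\Delta\cap\Z h$.
On $h$-invariant functions the difference operator $\partial_e$ is a multiple of
each $\partial_{h'}$, $h'\ne h$, in the integral group ring. Applying
$\prod_{h'\ne h}\partial_{h'}$ to the sum, we see that
$\partial_e^{|\Delta|-1}\phi_h$ is zero in the first case and integer valued in
the second. So $n\mapsto\phi_h(x+ne)$ is a bounded polynomial in the first case.
In the second it is a polynomial modulo $1$, and Weyl's theorem applies. $\Box$

\begin{prop}\label{dec}
There are a tiling $A$ by $F$, a set $\Delta$ as above, a finite index subgroup
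$\Lambda\subset\Lambda_\Delta$, and $h$-invariant maps $\psi_h:\Z^2\to\cV^*$
$(h\in\Delta)$ with finite range, such that
\begin{enumerate}
\item $\sum_{g\in A_x}v(g)=\sum_h\psi_h(x)(v)$ for all $x$ and all $v\in\cV$;
\item for each $U\in\cU$ and each coset of $\Lambda$, at most one of the
functions $\psi_h(\cdot)(U)$ is non-constant on that coset.
\end{enumerate}
\end{prop}

{\bf Proof.} Take any tiling $A$, and fix $y$ with $F_y\ne\emptyset$ and $g\in
K$. Apply Lemma \ref{dil} to $F-(y,0)$ with $r=1+j|K||F|!$. Averaging over $j\le
J$ and passing to a pointwise limit along a subsequence, we get
$$|(g-F_y)\cap A_x|=1-\sum_{h\in\Delta}\phi_h(x),$$
where $\phi_h\ge0$ is $h$-invariant. After grouping parallel vectors and taking
multiples, one set $\Delta$ serves for all $y$ and $g$.

If $x-x'\in\Lambda_\Delta$ and $h\ne h'$, then $x+\Z h$ meets $x'+\Z h'$, so
$\phi_h(x)+\phi_{h'}(x')\le1$. If $\phi_h$ had dense image modulo $1$ on a coset,
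the other $\phi_{h'}$ would therefore vanish there, and $\phi_h$ would be integer
valued there. This is absurd. By Lemma \ref{poly} each $\phi_h$ has finite range.
Choosing a basis of $\cV$ among the sets $g-F_y$, we obtain maps $\psi_h$ with
property (1). By Lemma \ref{poly} again, all the functions $\psi_h(\cdot)(U)$ are
invariant modulo $1$ under some $\Lambda\subset\Lambda_\Delta$ of finite index.

These properties hold throughout the $\Z^2$-orbit closure of $(A,(\psi_h))$.
Choose an ergodic invariant measure on it. For $U\in\cU$ consider the functions
$f=|U\cap A_0|\in\{0,1\}$ and $f_h=\psi_h(0)(U)$, and let $E_h$ be the conditional
expectation on $h$-invariant sets. The function
$E_hf-f_h=\sum_{h'\ne h}E_hf_{h'}$ is $\Lambda$-invariant. So on each of the
finitely many $\Lambda$-ergodic components, $E_hf-f_h$ is constant and $E_hf$ is
constant modulo $1$.

If $f_h$ is non-constant on a component, then $E_hf$ takes only the values $0$ and
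$1$ there, and so $f=E_hf$ there. If this happens for both $h$ and $h'$, then
$f_h-f_{h'}$ is constant on the component. In that case both functions are
invariant there under a subgroup of finite index. After shrinking $\Lambda$, at
most one $f_h$ is non-constant on each component. Almost every point of the orbit
closure now satisfies (2). $\Box$

\begin{theorem}\label{pos}
The set $F$ has a periodic tiling.
\end{theorem}

{\bf Proof.} Put $\Theta_h(x,g)=\sum_y\psi_h(x-y)(g-F_y)$. Then
$\sum_h\Theta_h=1$, so by Lemma \ref{poly} we may assume that each $\Theta_h$ is
$\Lambda$-invariant. On the $\Lambda$-translates of a wide strip parallel to $h$,
the map $\psi_h$ shows only finitely many patterns. Take two distant translates
with the same pattern, and repeat the part between them. This gives a periodic
map $\psi'_h$ with the following property : for each $x$ there is
$x_h\in x+\Lambda$ such that $\psi'_h(x-y)=\psi_h(x_h-y)$ whenever $y=0$ or
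$F_y\ne\emptyset$. In particular, replacing $\psi_h$ by $\psi'_h$ does not change
$\Theta_h$.

By Proposition \ref{dec}, the value of the functional $\sum_h\psi'_h(x)$ at
$U\in\cU$ equals $|U\cap A_{x_h}|$ for some $h$. By Lemma \ref{tree} this
functional is given by some $a_x:K\to\Z_{\ge0}$, which we choose periodically in
$x$. The function $a(x,g)=a_x(g)$ satisfies $1_F*a=\sum\Theta_h=1$. Hence it is
the indicator function of a periodic tiling. $\Box$

\section{Arithmetic configurations}

In sections 3--5 we fix $K=K_0\times L$ as in Theorem \ref{main}(2), a non-empty
finite set $W$ of Wang tiles, and distinct primes $p,q\ge5$ not dividing $|K|$.
Put $P=(pq)^3$. We write points of $\Z^2$ as $x=(u,s)$ and put $t=s+u$. By a {\it
form\/} we mean one of
$$s,\quad t,\quad s+t,\quad s+pt,\quad t+ps,\quad s+qt,\quad t+qs.$$
For each form $\ell$ let $h_\ell\in\Z^2$ generate its kernel. The first coordinate
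of $h_\ell$ is $1$, $2$, $p+1$ or $q+1$ up to sign.

For $\pi\in\{p,q\}$ define a homomorphism
$r_\pi:\Q_\pi^*\to\Z/2\times(\Z/\pi^2)^*$ by
$r_\pi(\pi^ja)=(j\bmod2,\ a\bmod\pi^2)$ for units $a$. We call the first entry
the {\it parity\/}. Let $\Sigma$ be the finite set of {\it states\/}
$$(a\bmod P,\ r_p(a),\ r_q(a),\ w),\qquad a\in\Z\setminus\{0\},\ w\in W.$$
A {\it configuration\/} assigns to each form $\ell$ a map
$\alpha_\ell=(\xi_\ell,\rho^p_\ell,\rho^q_\ell,w_\ell):\Z\to\Sigma$. We impose the
following rules, with a parameter $b\in\Z/P$, on the states $\alpha_\ell(\ell(x))$
at a point $x$. Here $\ell=c_1s+c_2t$ runs over the forms other than $s,t$.
\begin{enumerate}
\item[(a)] $\xi_t-\xi_s=b$ and $\xi_\ell=c_1\xi_s+c_2\xi_t$.
\item[(b)] For each $\pi$ there are $a,a'$ with
$(\rho^\pi_s,\rho^\pi_t,\rho^\pi_\ell)=(r_\pi(a),r_\pi(a'),r_\pi(c_1a+c_2a'))$.
\item[(c)] Let $\ell=s+ct$ with $c\in\{1,p,q\}$. Suppose that for both $\pi$ the
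parities of $\rho^\pi_s$ and $r_\pi(c)\rho^\pi_t$ are equal and differ from that
of $\rho^\pi_\ell$. Then $w_s=w_t$ if $c=1$, $w_s$ fits to the right of $w_t$ if
$c=p$, and $w_s$ fits above $w_t$ if $c=q$.
\end{enumerate}
A {\it clause\/} consists of forms $\ell_1=s$, $\ell_2=t$, $\ell_3\ne s,t$ and
states $\sigma_1,\sigma_2,\sigma_3$. It {\it occurs\/} at $x$ if
$\alpha_{\ell_i}(\ell_i(x))=\sigma_i$ for $i=1,2,3$. For each $b$ we list the
clauses that break a rule as $\mathrm{Cl}(b,i)$, $i\in\Z/n$. Repetitions are
allowed, so that $n\ge2$ does not depend on $b$.

\begin{prop}\label{conf}
One can compute a square-free integer $M$, coprime to $pq|K|$, with the following
properties. Let $\nu(u)$ be the number of primes dividing both $u$ and $M$.
\begin{enumerate}
\item If $W$ tiles the plane, there is a configuration in which no clause
$\mathrm{Cl}(u,i)$ occurs at any point $(u,s)$.
\item Let $\lambda$ be a permutation of $\Z/P$ and let $o\in\Z$. Suppose that in
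some configuration $\mathrm{Cl}(\lambda(u),\nu(u-o))$ never occurs at $(u,s)$.
Then $W$ tiles the plane, and $\alpha_s$ is not periodic.
\end{enumerate}
\end{prop}

By a {\it ball\/} in $\Z$ or $\Z^2$ we mean a coset of a subgroup whose index
divides a power of $pq$. A statement holds on a set {\it with error $\eta$\/} if,
in every ball contained in that set, the exceptions have relative upper Banach
density at most $\eta$. Given $\lambda$, a {\it fault\/} is a point $(u,s)$ at
which a rule with parameter $\lambda(u)$ is broken. Put $\epsilon=1/100$.

\begin{lemma}\label{gow}
One can compute $M$ so that, under the hypothesis of Proposition \ref{conf}(2),
the faults have relative upper Banach density at most $\epsilon$ in every ball.
\end{lemma}

{\bf Proof.} We take $M$ to be a product of distinct primes $m>pq|K|$. It suffices
to treat a coset of $d\Z^2$, where $d$ is a power of $P$. On it $b=\lambda(u)$ is
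constant. Let $\chi_i(x)$ indicate that $\mathrm{Cl}(b,i)$ occurs at $x$. For an
$n$-th root of unity $\zeta$ put $\phi_\zeta(u)=\zeta^{\nu(u-o)}$. The hypothesis
says that
$$\sum_{\zeta^n=1}\zeta^{-i}\chi_i(x)\phi_\zeta(u)=0.$$
Replace $x$ by $x+d\sum_{j=1}^3k_jh_{\ell_j}$ and average over $0\le k_j<M$. The
function $\chi_i$ becomes a product of three factors, the $j$-th of which does not
depend on $k_j$. The first coordinate of $dh_{\ell_j}$ is a unit modulo $M$. So
three applications of the Cauchy--Schwarz inequality bound the average of
$\chi_i\phi_\zeta$ by the Gowers norm $\|\phi_\zeta\|_{U^3(\Z/M)}$ (see
\cite{Go}). Hence the faults have density at most
$n^2\max_{\zeta\ne1}\|\phi_\zeta\|_{U^3(\Z/M)}$.

The eighth power of this norm is a product over $m\mid M$. A random
three-dimensional parallelepiped in $\Z/m$ has exactly one vertex at $o$ with
probability at least $1/(2m)$. So the factor for $m$ is at most
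$1-(1-\cos(2\pi/n))/(2m)$. Since $\sum1/m$ diverges, the product can be made as
small as we wish. $\Box$

\begin{lemma}\label{prop}
\begin{enumerate}
\item Assume the conclusion of Lemma \ref{gow}. Let $\ell_1,\ell_2,\ell_3$ be $s$,
$t$ and a third form in some order, and let $J\subset\Z^2$ be a ball. Suppose
$\alpha_{\ell_i}\in\Sigma_i$ on $\ell_i(J)$ with error $1/4$, for $i=1,2$. Suppose
also that these two conditions imply $\alpha_{\ell_3}\in\Sigma_3$ at every point
of $J$ that is not a fault. Then $\alpha_{\ell_3}\in\Sigma_3$ on $\ell_3(J)$ with
error $2\epsilon$.
\item Let $J_1,J_2\subset\Z$ be balls. If $f_1(n_1)=f_2(n_2)$ on $J_1\times J_2$
with error $\eta<1/3$, then $f_1$ and $f_2$ equal one and the same constant on
$J_1$ and $J_2$, with error $\eta$.
\end{enumerate}
\end{lemma}

{\bf Proof.} On each level set of $\ell_3$ in $J$, the forms $\ell_1$ and $\ell_2$
run through balls. So if $\alpha_{\ell_3}\notin\Sigma_3$ on this line, the faults
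on it have lower Banach density at least $1/2$. Counting faults in large
parallelograms gives (1).

For (2), take long segments of any two balls inside $J_1$ and $J_2$. Independent
random values of $f_1$ and $f_2$ on them agree with probability at least
$1-\eta-o(1)$. So one value has at least this frequency on both segments. Since
either segment can be varied while the other is kept, this value is always the
same. $\Box$

\medskip
{\bf Proof of Proposition \ref{conf}.} For (1), let $\omega:\Z^2\to W$ be a Wang
tiling. Choose $x^*\in P(\Z_p\times\Z_q)^2$ such that no component of any
$\ell(x^*)$ is an integer. Let $\alpha_\ell(m)$ be the state given by
$a=m-\ell(x^*)$ and $w=\omega(v_p(a),v_q(a))$. Rules (a) and (b) are clear. Two of
the three valuations in (c) must be equal, and the hypothesis of (c) shows that
they are the first two. So (c) holds as well.

We turn to (2). By rule (a) and Lemma \ref{prop}(2), the functions $\xi_s$ and
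$\xi_t$ are constant on each class modulo $P$, with error $\epsilon$. These
constants satisfy $\xi_t(m')-\xi_s(m)=\lambda(m'-m)$. So they are affine functions
with a common slope $\kappa$, which is a unit because $\lambda$ is a permutation.
We lift $\kappa$ to an integer. By Lemma \ref{prop}(1) there is $x^*\in\Z^2$ such
that, for all forms,
\begin{equation}\label{base}
\xi_\ell(m)=\kappa(m-\ell(x^*))\quad\mbox{with error }2\epsilon.
\end{equation}

We now study $r=r_p$, $\rho=\rho^p$ and $v=v_p$. Call $\ell$ {\it correct at level
$j$\/} if $\rho_\ell(m)=r(\kappa(m-\ell(x^*)))$ on the set $v(m-\ell(x^*))=j$. Call
it {\it roughly correct\/} if this holds after reducing the second entry modulo
$p$. The following claim also holds with $s$ and $t$ interchanged.

\smallskip
{\it Claim. Let $\ell=s+ct$ and $j\ge v(c)$. Assign the levels $j$, $j-v(c)$, $j$ to
$s,t,\ell$. If two of these forms are correct at their levels with error $1/4$,
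then the third is correct at its level, and roughly correct one level higher, with
error $4\epsilon$.\/}

\smallskip
Indeed, let $a_1+a_2+a_3=0$ be the values of $\kappa s,\kappa ct,-\kappa\ell$ at
$x-x^*$, ordered so that $a_3$ belongs to the third form. Work on a small ball where
$v(a_1)=v(a_2)=j$ and $v(a_3)\in\{j,j+1\}$. Rule (b) gives $a'_1+a'_2+a'_3=0$ with
$r(a'_1)=r(a_1)$ and $r(a'_2)=r(a_2)$, where $r(a'_3)$ determines the value of
$\rho$ for the third form. If $v(a'_1)=v(a'_2)$, this value is as claimed.
Otherwise the valuations differ by at least $2$, and $r(a'_3)$ is $r(-a_1)$ or
$r(-a_2)$. Since $p\ge5$, for given $a_3$ we can choose the leading digits of
$a_1,a_2$ in two ways that form disjoint sets. Applying Lemma \ref{prop}(1) to both
choices proves the claim.

Next we show by induction that $x^*$ can be chosen so that $s$, $t$, $s+pt$ and
$t+ps$ are correct at all levels $\le k$, with error $4\epsilon$. For $k=1$ this
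follows from (\ref{base}). Assume it for $k$, and translate so that $x^*=0$. By
the claim, $s$ and $s'=s+pt$ are roughly correct at level $k+1$.

Consider the points where the values $m$ of $s$ and $m'$ of $s'$ have valuation
$k+1$ and prescribed, different, leading digits. There $t$ has valuation $k$. The
leading digit of $m'$ differs from those of $m$ and $m'-m$. So, with error
$13\epsilon$, the two summands in rule (b) have equal valuation, and the second
entries add. Writing $[\rho]$ for the second entry, we get
$$[\rho_s(m)]-\kappa mp^{-k-1}\equiv[\rho_{s'}(m')]-\kappa m'p^{-k-1}\pmod{p^2}.$$
By Lemma \ref{prop}(2) both sides are constant with error $13\epsilon$. Varying
one leading digit at a time shows that the constant does not depend on these
digits. It is divisible by $p$, by rough correctness. Hence changing $s(x^*)$ by a
suitable multiple of $p^{k+2}$ makes $s$ and $s'$ correct at level $k+1$. We adjust
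$t(x^*)$ in the same way. The two changes disturb neither each other nor the lower
levels. The claim now reduces the errors from $13\epsilon$ to $4\epsilon$, which
completes the induction.

In the limit we obtain $x^*\in\Z_p^2$ for which $s$ and $t$ are correct at all
levels. By the claim, $s+ct$ is correct at all levels $j\ge v(c)$. If $\alpha_s$
had a period $d$, a multiple of $d$ would carry a ball of level $v(d)$ to a ball of
level $v(d)+1$. The parities on these balls differ, so $\alpha_s$ is not periodic.

The same argument applies to $q$, and we now regard $x^*$ as a point of
$(\Z_p\times\Z_q)^2$. For $i,j\ge0$ let $J_{ij}$ and $J'_{ij}$ be the classes of
$s(x^*)+p^iq^j$ and $t(x^*)-p^iq^j$ modulo $p^{i+1}q^{j+1}$. Split them into classes
modulo $p^{i+2}q^{j+2}$. Consider a product of two such classes on which
$(s+t)(x-x^*)$ has valuations exactly $i+1$ and $j+1$. There rule (c) gives
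$w_s=w_t$ with error $25\epsilon$. Any two classes on one side have a common partner
on the other. By Lemma \ref{prop}(2), $w_s$ on $J_{ij}$ and $w_t$ on $J'_{ij}$ equal
a single tile $\omega(i,j)$, with error $25\epsilon$.

Finally take a ball in $J_{i+1,j}\times J'_{ij}$ on which $(s+pt)(x-x^*)$ has
valuations $i+2$ and $j+1$. The total error is at most $75\epsilon<1$, so rule (c)
shows that $\omega(i+1,j)$ fits to the right of $\omega(i,j)$. Likewise
$\omega(i,j+1)$ fits above $\omega(i,j)$. Thus $W$ tiles a quadrant, and by
compactness it tiles the plane. $\Box$

\section{Colouring formulation}

Choose subgroups $0\subsetneq H'\subsetneq H\subsetneq K_0$, and put $\beta=[H:H']$.
From now on cosets of $H$ are called {\it classes\/}, and cosets of $H'$ are called
{\it slots\/}. A {\it block\/} is a subset of a class with one element in each slot
of that class. A {\it selector\/} is a union of slots, one from each class. A block
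meets each translate of a selector exactly once.

Fix disjoint blocks $Q_1,Q_2\subset H$ and a block $Q_3$ outside $H$. Fix distinct
$e_1,e_2,e_3\in Q_1\cup Q_2$ and distinct $j_1,j_2,j_3\in L$. Let $k_i$ be the
element of $Q_1$ in the slot of $e_i$.

For each form $\ell$ let $D_\ell$ be a cyclic group, the orders being distinct primes
larger than $|K|PM|\Sigma|$. We identify $\Sigma$ with a subset of
$D_\ell\setminus\{0\}$, and we regard the state $\sigma_i$ of a clause as an element
of $D_{\ell_i}$. The group of {\it colours\/} is $C=L\times D$, where
$D=\prod D_\ell$.

\medskip
{\bf A graph.} We use the following vertices and edges.
\begin{itemize}
\item A clique of {\it palette\/} vertices $[g]$, $g\in C$.
\item For each $\ell$, a {\it state\/} vertex of type $\ell$. It is joined to $[g]$ for
every $g$ outside $\Sigma\subset D_\ell$.
\item For each clause and $i=1,2,3$, a {\it pin\/} of type $\ell_i$. It is joined to
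the state vertex of that type, and to $[g]$ for every $g\ne\sigma_i,j_i$.
\end{itemize}
Each edge has the type of its non-palette ends; palette edges get an arbitrary type.
To each edge we attach $|C|-2$ new {\it spare\/} vertices of its type.

\medskip
{\bf Tokens and tests.} Each vertex $w$, spare or not, has a {\it row\/} of tokens
$(w,g,k)$. Here $g\in C$, and $k\in Q_1$ if $g=0$, while $k\in Q_3$ if $g\ne0$. There
are also {\it core\/} tokens $k\in Q_1\cup Q_2\cup Q_3$, and {\it shell\/} tokens
$(g,k)$ with $g\in C\setminus\{j_1,j_2,j_3\}$ and $k\in Q_1$. We call $k$ the {\it
height\/} of the token.

Put $U=\Z/PM$, and attach to $u\in U$ the clause $\mathrm{Cl}(u,\nu(u))$. A {\it
test\/} is one of the following partitions of the tokens into {\it cells\/}.
\begin{itemize}
\item In the {\it basic test\/}, numbered $0$, the rows are cells. The core and the
shell together form the {\it central cell\/}.
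\item For each edge there is an {\it edge test\/}. It agrees with the basic test,
except that the $|C|$ rows of the two ends and the spare vertices are regrouped
according to the value of $g$.
\item The {\it clause test\/} is the only one that depends on $u$. It is obtained
from the basic test by exchanging each shell token $(g,k)$ with $([g],0,k)$, with
three exceptions : $(\sigma_i,k_i)$ is exchanged with $(w_i,0,k_i)$, where $w_i$ is
the $i$-th pin of the clause at $u$.
\end{itemize}
In every cell, the heights can be split into $|C|$ blocks. A non-central cell inherits
the type of its row or edge. A row token has the type of its vertex, and a shell token
with $0\ne g\in D_\ell$ has type $\ell$. The missing types are chosen arbitrarily.

\medskip
{\bf The pattern.} Take cyclic groups $X_{i,\ell}$, $X'_\ell$ and $X''_\ell$, for each
test $i$ and form $\ell$, whose orders are distinct primes larger than $\beta|C|$ and
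than the number of tokens. Let $X$ be their product, and let $X^i$ be the product with
all $X_{i,\ell}$ omitted. For each $u$ we place the tokens in $X$ as follows; all
unspecified coordinates are zero.
\begin{itemize}
\item The non-central cells of type $\ell$ in test $i$ get distinct non-zero labels in
$X_{i,\ell}$. A token carries the label of its cell.
\item The row and shell tokens of type $\ell$ get distinct non-zero coordinates in
$X'_\ell$.
\item The token $(w,0,k)$ has coordinate $1$ in $X''_\ell$ if $w$ is a palette vertex
or the state vertex of type $\ell$.
\end{itemize}
Only the coordinates belonging to the clause test depend on $u$. Two tokens lie in
the same cell of test $i$ exactly when their places agree modulo $X^i$. The {\it
pattern\/} $B\subset\cP=U\times X\times K_0$ is the set of all triples ($u$, place,
height). These triples are distinct.

The {\it coordinates\/} of $\cP$ are $\Z/P$, the groups $\Z/m$ for primes $m\mid M$,
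the factors of $X$, and $K_0$. A {\it copy\/} of $B$ is its image under a product of
permutations, one of each coordinate, where the permutation of $K_0$ takes classes to
classes.

Let $G=\Z^2\times K$, $N_0=|X||D|$ and $N=|U|N_0$. Then $G/(N\Z\times\Z)=\cP\times C$.
We write $\bar\gamma$ for the image of $\gamma\in G$ in $\cP$. For a factor $c$ of
$X\times D$ with index $\ell$, choose $g_c\in\Z h_\ell$ that maps to $1$ in $c$ and to
$0$ in all other factors. We lift $a\in X\times C$ to
$\tilde a=a_L+\sum a_cg_c\in G$, where $0\le a_c<|c|$.

The {\it windows\/} of test $i$ are the sets $R+\widetilde{X^i}$, where $R$ is a
selector. The basic test also has {\it twisted windows\/}. To get one, choose $\ell$
and $a\in X''_\ell$, and move by $N_0h_\ell$ those points of $R+\widetilde{X^0}$ whose
coordinate in $X''_\ell$ is $a$.

\begin{prop}\label{sound}
Suppose $A\subset G$ meets each translate of each window at most once. Suppose also
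that $A$ meets $\gamma+\widetilde C$ exactly once whenever $\bar\gamma$ lies in a
certain copy of $B$. Then $W$ tiles the plane, and $A$ is not periodic.
\end{prop}

{\bf Proof.} For $x\in\Z^2$, the part of the copy lying over the $U$-coordinate of
$N_0x$ is a full set of tokens. Put a token with place $a$ and height $k$ in the copy
at $\gamma=N_0x+\tilde a+k$. Its colour at $x$ is the element $g\in C$ with
$\gamma+\tilde g\in A$. If two tokens of a cell have the same height, or heights in
different classes, then they lie in one translate of a window. So their colours
differ.

In the row of $w$, the tokens of a given height in $Q_3$ use $|C|-1$ colours. Hence all
the tokens $(w,0,k)$ have the remaining colour, which we call the colour of $w$ at $x$.
The edge tests show that adjacent vertices have different colours. Let $w$ be a palette
vertex or the state vertex of type $\ell$. A twisted window shows that the colour of
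$(w,0,k)$ at $x+h_\ell$ avoids the same $|C|-1$ colours. So $w$ has the same colour at
$x$ and at $x+h_\ell$.

We may therefore define $\alpha_\ell(\ell(x))$ to be the state $\sigma$ for which the
state vertex of type $\ell$ has the colour of $[\sigma]$. Suppose the clause attached
to the tokens at $x$ occurs at $x$. Then its pins have the colours of
$[j_1],[j_2],[j_3]$. In the clause test the central cell now contains tokens of all
colours with heights in $Q_1$. No colour is left for the core tokens in $Q_3$, which is
a contradiction.

The clause attached at $x=(u,s)$ is $\mathrm{Cl}(\lambda(u),\nu(u-o))$ for a fixed
permutation $\lambda$ and a fixed $o$. So Proposition \ref{conf}(2) applies. If $A$
were periodic, $\alpha_s$ would be periodic too. $\Box$

\begin{prop}\label{compl}
If $W$ tiles the plane, there is a set $A_0\subset G$ such that for all $\gamma\in G$,
\begin{enumerate}
\item $|A_0\cap(\gamma+\widetilde C)|=1_B(\bar\gamma)$;
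\item $|A_0\cap(\gamma+\Xi)|=1_{B+X^i+K_0}(\bar\gamma)$ for each window $\Xi$ of each
test $i$.
\end{enumerate}
\end{prop}

{\bf Proof.} Take the configuration of Proposition \ref{conf}(1). At each
$x\in N_0\Z\times\Z$ we colour $[g]$ by $g$, and the state vertex of type $\ell$ by
$\alpha_\ell(\ell(x))$. The $i$-th pin of a clause is {\it on\/} if
$\alpha_{\ell_i}(\ell_i(x))=\sigma_i$. It gets the colour $j_i$ if it is on, and
$\sigma_i$ otherwise. The spare vertices of an edge get the colours not used by its
ends. We can arrange that the colour of each vertex of type $\ell$ is a function of
$\ell(x)$ that stays in one coset of $L\times D_\ell$.

The token $(w,g,k)$ gets the colour of $w$ plus $g$. A shell token gets the colour of
the token with which it is exchanged. Some pin of the clause attached to $x$, say the
$i_0$-th, is not on. Colour $Q_3$ by $j_{i_0}$. In each slot of $H$ give the two core
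tokens the other two of $j_1,j_2,j_3$, in such a way that $e_i$ gets $j_i$ whenever the
$i$-th pin is on. Then, for each such $i$, change the colour of $e_i$ to $\sigma_i$. The
shell token $(\sigma_i,k_i)$, which lies in the same slot, has the colour $j_i$. It
follows that
\begin{equation}\label{rain}
\mbox{in each cell, the heights of the tokens of each colour form a block.}
\end{equation}
Let $A_0$ consist of the points $x+\tilde a+k+\tilde g$, where $a,k,g$ are the place,
height and colour of a token at $x$. We count them with multiplicity; (1) will show that
they are distinct.

We use the following observation. If a set is invariant under $|c|g_c$, then sliding it
by a multiple of $g_c$ does not change the number of its points in any translate of
$\{0,\ldots,|c|-1\}g_c$. Fix a token and a class of $x$ modulo $N\Z\times\Z$. If the
colour is constant, the corresponding points may slide along any $g_c$. If it is a
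function of $\ell(x)$, they may slide along any $g_c$ with index $\ell$, separately on
each line $\ell(x)=\mbox{const}$.

For every token, including the core tokens, the $D$-component of the colour varies only
in one factor $D_\ell$, and only as a function of $\ell(x)$. Sliding it to zero proves
(1).

A row or shell token whose colour varies with $\ell(x)$ has non-zero coordinates only in
factors of $X$ with index $\ell$. The core is placed at $0$. So we can slide along the
factors of $X^i$ until all tokens of each cell of test $i$ have the same place. By
(\ref{rain}) this proves (2) for the untwisted windows.

For a twisted window we slide along all factors of $X^0$ except $X''_\ell$. The only
cells that are not brought to one place are the rows of the palette and of the state
vertex of type $\ell$. Their colours are invariant under $x\mapsto x+N_0h_\ell$. Hence
the number of points of $A_0$ in the part of the window that is moved does not change
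when it is moved. $\Box$

\section{Forcing the pattern}

We say that $A$ {\it solves\/} a finite set $\Phi$ if it meets every translate of $\Phi$
exactly once, that is, if $(-\Phi)\oplus A$ is the whole group. We now build a finite
list of such {\it equations\/} whose solutions satisfy the hypotheses of Proposition
\ref{sound}.

\medskip
{\bf Coordinates.} A {\it pair\/} consists of two cyclic groups of the same prime order,
one a {\it position\/} coordinate and the other a {\it value\/} coordinate. We use pairs
of two kinds. The coordinates of a {\it tag\/} are called its input and output. A {\it
switch\/} has position coordinate $Y$ and value coordinate $Z$. It comes with at least
two {\it modes\/}, and with one tag for each mode. The pairs are the following.
\begin{itemize}
\item For each test $i$, a switch $(Y_i,Z_i)$ with modes {\it on\/} and {\it off\/}.
\item For each coordinate $c$ of $\cP$, some {\it name tags\/}, with a fixed surjection
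from bit strings indexed by these tags onto $c$. For $c=K_0$ we require the class to be
determined by a subset of the bits, and we call the corresponding tags {\it class
tags\/}. Every element of a class is to arise from one fixed string of class bits.
\item A switch {\it stage\/} with modes {\it main\/} and {\it auxiliary\/}.
\item A switch {\it side\/} with modes {\it front\/} and {\it back\/}.
\item A switch {\it task\/}, with a mode $i$ for each test, and a mode $(c,a)$ for each
coordinate $c$ of $\cP$ and each $a\in c$.
\end{itemize}
The primes are chosen in this order : the tags of the $Y_i$, the $Y_i$, the name tags,
the tags of the last three switches, and these three switches. Each prime exceeds $N|K|$
times the product of the earlier ones. If the tags of a switch have orders $r_a$, we
also require
\begin{equation}\label{size}
|Y|=\sum_a n_a\prod_{b\ne a}r_b
\end{equation}
with positive integers $n_a$, where $n_{\rm on}$ is a multiple of $N|K|$ in the case of
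$Y_i$. Every sufficiently large integer has this form.

Let $\Pi$ be the product of these primes, and put $N'=\beta|L|\Pi$ and $N''=N|K_0|\Pi$.
We work in a new copy $G'$ of $\Z^2\times K$, and identify $G$ with its subgroup
$N'\Z\times N''\Z\times K$. Let $\Lambda=NN'\Z\times N''\Z$. By the Chinese remainder
theorem,
$$G'/\Lambda=\cP\times C\times S\times E\times(\mbox{the product of all the pairs}).$$
Here $S=\Z/\beta|L|\times\Z/|D|$ has order $\beta|C|$, and $E=\prod_cE_c$, where $E_c$ is
cyclic of order $|c|$ for each coordinate $c$ of $\cP$. We count $\cP$ and $S$ among the
position coordinates, and $E$ among the value coordinates. Thus
$\Omega=(G'/\Lambda)/C$ is the product of the positions and the values.

\medskip
{\bf Conditions.} Let $\Phi_0\subset G'$ be a lift of the group of all values, with
$0\in\Phi_0$. Our first equations are $\widetilde C+\Phi_0$, and the sets obtained from it
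by replacing $0\in\Phi_0$ with one of finitely many generators of the kernel of
$G'\to\Omega$. Together they say that $|A\cap(\gamma+\widetilde C)|$ depends only on the
image of $\gamma$ in $\Omega$, and is the indicator function of the graph $T$ of a map
from positions to values. We write $f=(f_c)$ and $z_i$ for the components of this map in
$E$ and $Z_i$.

Let $V$ be a product of value coordinates, and let $\Phi$ be a set of $|V|$ elements of
$(\mbox{positions})\times V$. The statement that the projection of $T$ solves $\Phi$ will
be called a {\it condition\/}. It is expressed by an equation : multiply $\Phi$ by the
other value coordinates, lift to $G'$, and add $\widetilde C$. The condition holds {\it at
a position\/} $\omega$ if it holds for all translates of $\Phi$ by $\{\omega\}\times V$.
Here are three examples.
\begin{itemize}
\item For a position $h$, the set $(V\setminus\{0\})\cup\{h\}$ says that the $V$-value is
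$h$-invariant.
\item A group of positions of order $|V|$ says that the $V$-value is bijective on its
cosets.
\item For a tag, the lines of all slopes other than $0$ and $1$ say that every chord of
the map from input to output has slope $0$ or $1$. This map is then affine. We call its
slope the {\it bit\/} of the tag.
\end{itemize}

\begin{lemma}\label{guard}
Let $\Phi$ be a condition on $V$, and let $\theta$ be a tag outside $V$ of order $r>|V|$.
Suppose that the $V$-value does not depend on the input of $\theta$, and that $\Phi$ has
coordinate zero in this input. Suppose also that $\theta$ is affine of slope $0$ or $1$,
and is invariant under the position components of $\Phi$. For $b\in\{0,1\}$ there is a
condition, depending only on $\Phi,\theta,b$, that holds at $\omega$ if and only if
$\Phi$ holds at $\omega$ or the bit of $\theta$ at $\omega$ is not $b$.
\end{lemma}

{\bf Proof.} Write $V=\{v_1,\ldots,v_m\}$ and $\Phi=\{\phi_1,\ldots,\phi_m\}$. In the
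plane of $\theta$, let $[j,k]$ be the intersection of the $j$-th line of slope $b$ with
the $k$-th line of the other slope. Take the set of points $(v_j+\phi_k,[j,k])$ for
$j,k\le m$, together with $(v,[j,j])$ for $v\in V$ and $m<j\le r$. Its part over a line of
slope $b$ is $v_j+\Phi$ or $V$. Its part over a line of the other slope is $V+\phi_k$ or
$V$, and these are met exactly once by every graph. $\Box$

\medskip
A switch is {\it in mode $a$\/} at a position if the tag of $a$ has bit $1$. The bits of
the name tags define the {\it name\/} of a position, an element of $\cP$. We impose the
following conditions.
\begin{enumerate}
\item[(C1)] Every tag is affine of slope $0$ or $1$. Apart from its input, a tag of a
switch depends only on that switch. A name tag for $c$ depends, apart from its input,
only on $c$ and the stage; class tags are also $H$-invariant. The value $f$ depends on no
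input, and $z_i$ depends on no inputs except those of the tags of $Y_i$. The values of
the last three switches do not depend on $\cP$.
\item[(C2)] For each switch, with the other positions fixed, the map from
$Y\times(\mbox{inputs of its tags})$ to $Z\times(\mbox{outputs of its tags})$ is
bijective.
\item[(C3)] In the main stage, the name tags do not depend on $\cP$, and $z_i$ does not
depend on the task. If in addition all $Y_i$ are on, then $f$ does not depend on $\cP$.
\item[(C4)] In task $i$ at the front, $z_i$ does not depend on the stage.
\item[(C5)] In the auxiliary stage and task $i$, the value $z_i$ does not depend on the
side at positions whose name is in $B$, and it does not depend on $\cP$ at the back.
\item[(C6)] In the auxiliary stage and task $(c,a)$, with all $Y_i$ on, the value $f_c$
is bijective along $c$ at the front and constant along $c$ at the back. It does not
depend on the side at positions whose name has $c$-coordinate $a$.
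\end{enumerate}
The conditions (C1) and (C2) are among the three examples. Given (C1), we obtain
(C3)--(C6) by applying Lemma \ref{guard} repeatedly, adding the relevant tags in
increasing order. The order in which the primes were chosen guarantees $r>|V|$ at each
step.

Finally, let $E^i$ be the product of the $E_c$ over the coordinates $c$ of $U\times X$
that are not in $X^i$. For each window $\Xi$ of test $i$ we add the equation
\begin{equation}\label{win}
\Xi+\Big(\mbox{a lift of }\ S\times Y_i\times E^i\times Z^i\times(\mbox{all outputs})\Big),
\end{equation}
where $Z^i$ is the product of the value coordinates of all switches other than $Y_i$. A
selector has $|K_0|/\beta$ elements, so all our equations have size $|C||E|\Pi$.

\begin{prop}\label{force}
If $A\subset G'$ solves all these equations, then $W$ tiles the plane and $A$ is not
periodic.
\end{prop}

{\bf Proof.} By (C2), the output of a tag of a switch is equidistributed as $y\in Y$ and
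the input vary. If its bit were always $0$, its order would divide $|Y|$. So every mode
occurs. We choose one element of $Y$ for each mode of each switch, and use only these. We
keep all $Y_i$ on, and we fix the inputs and the coordinate in $S$.

In the auxiliary stage, the name is a product of maps $c\to c$. If two elements of $c$ had
the same name $a$, then (C6) would make $f_c$ agree on them at the front, where it is
bijective. So these maps are permutations. The one on $K_0$ takes classes to classes, by
(C1). Thus the points of $\cP$ whose name is in $B$ form a copy $B'$ of $B$.

By (C5), $z_i$ is constant on $B'$ in the auxiliary stage, in task $i$, at the front. By
(C4) and (C3), it is constant on $B'$ at the front in the main stage, for every task. There
all the other values are constant on $\cP$, by (C1) and (C3). So after a translation $T$
contains $B'\times\{0\}$. By (\ref{win}), $A$ meets each translate of each window at most
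once. Hence Proposition \ref{sound} applies to $A\cap G$. $\Box$

\medskip
It remains to construct a solution. A {\it layout\/} is a map $\cP\times S\to C\times E$.
It is {\it good for test $i$\/} if its graph solves $\overline\Xi\times S\times E^i$ for
every window $\Xi$ of that test.

\begin{lemma}\label{lay}
There is a layout $\phi_*$ that is good for all tests, and whose $E_c$-component is
bijective along $c$ for every $c$. For each test $i$ there is a layout $\phi_i$, good for
$i$, with the following property. On each set $B\times\{y\}$, $y\in S$, its $E$-component
is a constant $\eta_i(y)$, and its colours define a periodic subset of $G$ that satisfies
Proposition \ref{compl}(2) for test $i$.
\end{lemma}

{\bf Proof.} For untwisted windows it suffices that, in each coset of
$K_0\times X^i\times S$, the points with a given value modulo $E^i$ have heights forming a
block.

Identify $S$ with $C\times\{1,\ldots,\beta\}$ as a set. Choose bijections
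$\tau_1,\ldots,\tau_\beta:K_0\to E_{K_0}$ such that the $\beta$ preimages of each point form
a block. At the point $(g,b)\in S$, let $\phi_*$ have colour $g$, let its $E_{K_0}$-component
be $\tau_b$ of the height, and let its other components copy the coordinates in $U\times X$.
This satisfies the criterion. Modulo $E^0$ it does not depend on $u$, so twisting has no
effect.

A coset of $K_0\times X^i\times S$ has $\beta$ times as many points as there are values modulo
$E^i$. It meets $B\times S$ in the empty set or in the product of a cell with $S$. Split this
cell into $|C|$ blocks, one of each colour. Choose the $\eta_i(y)$ distinct modulo $E^i$, which
is possible since $|X^i|\ge|S|$. Within each class, equally many of the remaining points have
their height in each slot. So they split into blocks, to which we assign the unused values.

For the basic test we do this at $u=0$ only. We transport the result to each other $u$ by a
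bijection that takes each token to itself and changes, besides $u$, only the coordinates of
the clause test. Then twisting again has no effect. $\Box$

\medskip
{\bf Proof of Theorem \ref{red}.} The sets $F_j$ are the negatives of our equations, and the
construction is effective. By Proposition \ref{force}, it remains to solve the equations when
$W$ tiles the plane.

Using (\ref{size}), split each switch into parts $Y^a$ of size $n_a\prod_{b\ne a}r_b$. On $Y^a$
let the output of tag $a$ equal its input. Let the other tags be constant in their inputs, each
vector of constants being used $n_a$ times. Regard each pair $(y,\iota)$ as an edge from the
input vector $\iota$ to the resulting output vector. This bipartite multigraph is $|Y|$-regular.
By K\"onig's theorem it has a proper edge colouring $\pi_Y(y,\iota)\in Z$. Then $\pi_Y$ satisfies
(C2), and it is bijective in $y$ for each $\iota$. For the last three switches we take $\pi_Y$ as
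the value. The name tags are zero in the main stage. In the auxiliary stage they spell out the
true coordinates in $\cP$.

Since $|C\times E|=N|K|$ divides $n_{\rm on}$, there is a free action of $C\times E$ on
$Y_i^{\rm on}$ that preserves the tags. Choose an equivariant map
$\varepsilon_i:Y_i^{\rm on}\to C\times E$. Let $\delta_i$ be the layout equal to $-\phi_i$ outside
$B\times S$, and to $(0,-\eta_i)$ on $B\times S$. The layout $\phi_i+\delta_i$ vanishes, except
for its colours on $B\times S$.

We next define layouts $\phi$ and $d_i$ that depend on the modes of the last three switches. In
the main stage, $\phi=\phi_0+\delta_0$ and $d_i=\delta_i$. In the auxiliary stage,
$d_i=\phi-\phi_*$ for all $i$, and $\phi$ is given by the table
$$\begin{array}{c|cc}
&\mbox{front}&\mbox{back}\\ \hline
\mbox{task }j&\phi_*+\delta_j&\phi_*+(0,-\eta_j)\\
\mbox{task }(c,a)&\phi_*&\phi_*\mbox{ with its argument in $c$ replaced by $a$.}
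\end{array}$$
Let $\xi\in\cP\times S$. When all $Y_i$ are on, we put
$$(\mbox{colour},f)=\phi(\xi)+\sum_i\varepsilon_i(y_i),\qquad
z_i=\pi_{Y_i}(y_i+d_i(\xi),\iota).$$
Otherwise we put $(\mbox{colour},f)=\phi_*(\xi)$ and $z_i=\pi_{Y_i}(y_i,\iota)$. This defines a
$\Lambda$-invariant subset of $G'$. Condition (C2) holds because the action preserves the tags,
and the remaining conditions can be read off from the definitions.

In the main stage with all $Y_i$ on, fix every position coordinate outside $\cP$. All the values
are then constant on $B$. So the points lying over $B$ are contained in one translate of $G$. We
replace them by the corresponding translate of the set $A_0$ of Proposition \ref{compl}. Let $A$
be the result of making all these replacements. By part (1) of that proposition, $T$ is unchanged,
so (C1)--(C6) still hold.

We now check (\ref{win}) for test $i$. By Proposition \ref{compl}(2) and Lemma \ref{lay}, we may do
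so for the periodic set defined as above with $\phi=\phi_i+\delta_i$ in the main stage. In a
translate of (\ref{win}), the inputs, the positions of the other switches, and the value $z_i$ are
fixed. Write $z_i=\pi_{Y_i}(y',\iota)$. For each $\xi$, exactly one $y_i$ produces this value. If
$y'$ is off, or some other $Y_j$ is off, then $y_i=y'$ and the layout we see is $\phi_*$. Otherwise
$y_i=y'-d_i(\xi)$, and the layout we see is
$$\phi(\xi)-d_i(\xi)+\varepsilon_i(y')+\sum_{j\ne i}\varepsilon_j(y_j).$$
This differs by a constant from $\phi_i$ or from $\phi_*$. In every case it is good for test $i$,
so the translate is met exactly once. $\Box$

\section{Proof of the main theorem}

The last step merges several tiles into one without changing $K$.

\begin{lemma}\label{stack}
Let $K$ be a finitely generated abelian group, and let $F_1,\ldots,F_m$ be finite subsets of
$\Z^2\times K$ of equal size. One can compute a set $F$, with the same projection to $K$ as
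$\bigcup F_i$, that has a tiling if and only if the $F_i$ have a common tiling. If $F$ has a
periodic tiling, then the $F_i$ have a common periodic tiling.
\end{lemma}

{\bf Proof.} We first find $r$ and a partition $(S_1,\ldots,S_m)$ of a complete residue system
modulo $r$ such that each $S_i-S_i$ contains all integers $d$ with $|d|<r$. For each $0\le e<r$,
choose $e$ or $e+r$ at random and put it in a random part. Given $i$ and $0<d<r$, there are at
least $r/3$ disjoint pairs of residues that differ by $d$. Each pair puts $d$ in $S_i-S_i$ with
probability at least $1/(4m^2)$. So the partition exists for large $r$, and it can be found by
search.

Let $\mu$ multiply the first coordinate by $r$. Regard $S_i$ as a subset of the first axis, and put
$F=\bigcup(\mu F_i+S_i)$. If $A$ is a common tiling by the $F_i$, then $\mu A$ is a tiling by $F$.

Conversely, let $A$ be a tiling by $F$. Define $A'$ by replacing the first coordinate $u$ of each
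point with $\lfloor u/r\rfloor$. If the images of two points of $A$ gave overlapping translates of
$F_i$, then by the choice of $S_i$ the points themselves would give overlapping translates of $F$.
So the translates of $F_i$ by $A'$ are disjoint, and $A'$ has density $r/|F|=1/|F_i|$. The uncovered
set therefore has density zero for every $i$. Hence some limit of translates of $A'$ is a common
tiling. If $A$ is periodic, then so is $A'$, and the uncovered sets are empty. $\Box$

\medskip
{\bf Proof of Theorem \ref{main}.} In case (1) the conjecture is Theorem \ref{pos}. To decide
whether $F$ tiles, we search at the same time for a periodic tiling and for a finite set that
cannot be covered by disjoint translates of $F$. By compactness one of the searches ends.

In case (2), Theorem \ref{red} and Lemma \ref{stack} produce from $W$ a set $F$ that has no periodic
tiling, and that tiles $G$ exactly when $W$ tiles the plane. Any $W$ that tiles the plane gives a
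counterexample to the conjecture. Undecidability follows from Berger's theorem \cite{Be} that it is
undecidable whether $W$ tiles the plane. $\Box$

\medskip
{\bf Proof of Corollary \ref{dich}.} Write $K$ as a product of cyclic groups of prime power order,
and assume there are at least two factors. If the order of some factor has at least three prime
factors, take that factor as $K_0$; by hypothesis the complement has order at least $3$. Otherwise
take as $L$ any factor of order at least $3$, or $(\Z/2)^2$ if there is none. In each case Theorem
\ref{main}(2) applies. $\Box$

\medskip
{\bf Proof of Corollary \ref{thin}.} Given $F\subset\Z^2\times\Z/24$ with $0\in F$, let $F_1$ be its
lift to $\Z^2\times\{0,\ldots,23\}$. Obtain $F_2$ from $F_1$ by moving $0$ to $(0,0,24)$. A common
tiling by $F_1$ and $F_2$ is invariant under $(0,0,24)$. So the common tilings are exactly the lifts
of the tilings by $F$. Now apply Lemma \ref{stack} with $K=\Z$, and Theorem \ref{main}(2). $\Box$

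\begin{thebibliography}{GT3}
\bibitem[AL]{AL} S. Aanderaa and H. Lewis, Linear sampling and the $\forall\exists\forall$ case of
the decision problem, J. Symbolic Logic 39 (1974), 519--548.
\bibitem[Be]{Be} R. Berger, The undecidability of the domino problem, Mem. Amer. Math. Soc. 66 (1966).
\bibitem[Bh]{Bh} S. Bhattacharya, Periodicity and decidability of tilings of $\Z^2$, Amer. J. Math.
142 (2020), 255--266.
\bibitem[DL]{DL} E. Demaine and S. Langerman, Tiling 3D space by (translates of) a single polycube is
undecidable, arXiv:2610.12392.
\bibitem[FFS]{FFS} A.-H. Fan, S. Fan and R. Shi, Compact open spectral sets in $\Q_p$, J. Funct.
Anal. 271 (2016), 3628--3661.
\bibitem[Go]{Go} W. T. Gowers, A new proof of Szemer\'edi's theorem, Geom. Funct. Anal. 11 (2001),
465--588.
\bibitem[GT1]{GT1} R. Greenfeld and T. Tao, The structure of translational tilings in $\Z^d$,
Discrete Anal. (2021), Paper No. 16.
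\bibitem[GT2]{GT2} R. Greenfeld and T. Tao, A counterexample to the periodic tiling conjecture, Ann.
of Math. 200 (2024), 301--363.
\bibitem[GT3]{GT3} R. Greenfeld and T. Tao, Undecidability of translational monotilings, J. Eur.
Math. Soc. (2025), doi:10.4171/JEMS/1673.
\bibitem[LW]{LW} J. Lagarias and Y. Wang, Tiling the line with translates of one tile, Invent. Math.
124 (1996), 341--365.
\bibitem[N]{N} D. J. Newman, Tesselation of integers, J. Number Theory 9 (1977), 107--111.
\bibitem[O]{O} OpenAI, A translational tile with no fully periodic tiling in dimension three,
preprint (2026), github.com/openai/math.
\bibitem[St]{St} S. Stein, Algebraic tiling, Amer. Math. Monthly 81 (1974), 445--462.
\bibitem[T]{T} R. Tijdeman, Decomposition of the integers as a direct sum of two subsets, in Number
Theory (Paris, 1992--1993), Cambridge Univ. Press, 1995, 261--276.
\end{thebibliography}
\end{document}
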